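# Almost-everywhere failure of linear response for Hénon attractors and quadratic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** On Benedicks–Carleson parameter sets close to $(2,0)$, we show that the Hölder exponent of the SRB measure of the Hénon map, as a function of the parameter, is $1/2$ up to an arbitrarily small error. In particular, linear response fails for generic $C^r$ observables at almost every such parameter, and it cannot be restored by passing to a subset of positive measure. For the quadratic family we prove the same at almost every Collet–Eckmann parameter, with exponent exactly $1/2$ and generic $C^\infty$ observables.

## 1. Introduction

Let $f_{a,b}(x,y)=(1-ax^2+y,\,bx)$. Benedicks and Carleson [BC] found a positive measure set of parameters for which $f_{a,b}$ has a strange attractor. Benedicks and Young [BY93] showed that it carries a unique SRB measure $\mu_{a,b}$.

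For uniformly hyperbolic attractors, SRB averages are differentiable in the parameter [Ru97]. This is called *linear response*. For Hénon maps the question is asked in the sense of Whitney: do the averages agree with a differentiable function on a large set of parameters?

### Previous results

* **Hénon maps.** Alves, Carvalho and Freitas proved that $\mu_{a,b}$ is weak\* continuous on the Benedicks–Carleson set [ACF], and that its entropy is continuous [ACF2]. To my knowledge, no upper or lower bound on the modulus of continuity has been published. The problem is raised in [Ba] and [BBS]. Ruelle's nonrigorous analysis [Ru11] suggests that tangencies obstruct linear response when the stable dimension is below $1/2$.
* **Quadratic maps.** Baladi, Benedicks and Schnellmann [BBS] proved the upper bound $|a'-a|^{1/2}|\log|a'-a||^\Gamma$ at almost every Collet–Eckmann parameter $a$, for $a'$ in a set of density one at $a$. They proved a lower bound $c|a'-a|^{1/2}$ along certain sequences converging to Misiurewicz–Thurston parameters, which form a countable set. They conjectured a similar lower bound at more typical parameters. As Baladi and Smania point out [BS], bounds along sequences may still be compatible with Whitney differentiability.
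* **Piecewise expanding maps.** Here de Lima and Smania [dLS] proved that the response is not Lipschitz on any set of positive measure.

### New results

Let $E\subset\mathbb R$ be measurable. Call $\mathcal R:E\to\mathbb R$ **$\gamma$-rough** if, for almost every $a\in E$, the set
$$\{a'\in E:\ |\mathcal R(a')-\mathcal R(a)|>|a'-a|^\gamma\}$$
has upper Lebesgue density one at $a$. By the density theorem, such a function is not $\gamma'$-Hölder on any set of positive measure when $\gamma'>\gamma$. If $\gamma<1$, it does not agree with a differentiable function on any set of positive measure.

**Theorem A.** *Let $\kappa>0$ and $r\in\mathbb N$. There is a Benedicks–Carleson set $\mathcal E=\{(a,b):0<b<b_0,\ a\in E_b\}$, with every $E_b$ of positive measure, for which the following hold.*

1. *$\mathcal E$ is an increasing union of sets $\mathcal E^L$, $L\in\mathbb N$, such that for parameters in $\mathcal E^L$ and Lipschitz $\varphi:\mathbb R^2\to\mathbb R$,*
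$$|\mu_{a,b}(\varphi)-\mu_{a',b'}(\varphi)|\le C_L\|\varphi\|_{\rm Lip}\,|(a,b)-(a',b')|^{1/2-\kappa}.$$
2. *For each $0<b<b_0$ and each $\varphi$ in a residual subset of $C^r([-2,2])$, the function $a\mapsto\int\varphi(x)\,d\mu_{a,b}$ is $(\frac12+\kappa)$-rough on $E_b$.*

**Theorem B.** *Let $E$ be the set of Collet–Eckmann parameters of $q_a(x)=1-ax^2$, and let $\mu_a$ be the absolutely continuous invariant probability of $q_a$. For $\varphi$ in a residual subset of $C^\infty([-2,2])$, the function $a\mapsto\mu_a(\varphi)$ is $\gamma$-rough on $E$ for every $\gamma>1/2$.*

Almost every nonregular quadratic parameter is Collet–Eckmann [AM]. So Theorem B shows that the exponent in [BBS] is optimal almost everywhere.

In Theorem A, $\kappa$ and $r$ are fixed before $b$. I do not obtain $C^\infty$ observables for a fixed $b>0$, and neither theorem identifies a specific observable.

### Method

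Near $a=2$, derivatives cannot grow faster than $2^{(1+\eta)n}$, while along critical orbits they grow at least like $2^{(1-\eta)n}$. This pinching lets Cauchy estimates replace the usual distortion arguments. It shows that nearly all of the unstable manifold consists of analytic arcs and nondegenerate folds (§§3–4), and it gives the upper bound (§5).

The folds create inverse square root spikes in the $x$-marginal of the measure. A parameter change of size $\varepsilon$ moves a spike of weight about $\varepsilon^{1/2}$ by an almost macroscopic distance. This picture comes from [Ru09, Ru11, BBS]. The difficulty is that a whole Cantor set of spikes moves at once, so their contributions might cancel. In §6 we build a test function that annihilates the regular part of the measure and detects the spikes with a definite sign.

## 2. What we use from the Benedicks–Carleson theory

Write $f=f_{a,b}$ and $e=(0,1)$. Let $z^*$ be the fixed point near $(1/2,0)$, let $\nu\approx-2$ be its unstable eigenvalue, and let $W$ be its unstable manifold, with unit tangent $\tau$. Let $\xi:\mathbb C\to\mathbb C^2$ be the entire parametrization with $\xi(0)=z^*$, $\xi_1'(0)=1$ and $f\xi(t)=\xi(\nu t)$. It depends holomorphically on $(a,b)$. Fix a small $t_0$ and put
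$$I=[-t_0,t_0],\qquad z_n(t)=(x_n(t),y_n(t))=f^n\xi(t),\qquad D_n=|z_n'(t)|.$$
The norm $\|\cdot\|_{\rm Lip}$ includes the supremum norm.

Fix a small $\eta>0$ and set
$$\lambda=2^{1-\eta},\qquad\Lambda=2^{1+\eta}.$$
The construction of [BC] can be carried out with any growth exponent below $\log2$. We choose it so that the rates in (F1) and (F2c) below are at least $\lambda$. The other constants are chosen in the usual order: the half-width $d$ of the critical strip, then an interval $[a_0,a_1]$ close to $2$ with $a_1<2$, and finally $b_0$. We may take $a_0$ as close to $2$, and then $b_0$ as small, as we wish. This gives sets $E_b\subset[a_0,a_1]$ of positive measure. We exclude no further parameters.

The constants $C_*,c_*>0$ below do not depend on $b$. The facts we need are summarized in [ACF, §§3–4].

**(F1) The critical set** ([BC]; [ACF, §3.4]). There is a countable set $\mathcal C\subset W\cap\{|x|<10b\}$. At each $\zeta\in\mathcal C$ the slope of $W$ is at most $C_*b$, and
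$$|Df^j(\zeta)e|\ge\lambda^{j-1},\qquad|Df^j(\zeta)\tau|\le(C_*b)^j\qquad(j\ge0).$$
One point of $\mathcal C$ lies on the nearly horizontal arc of $W$ through $z^*$. For $0<s<1$, the set $\mathcal C$ is covered by $C_*s^{-C_*/|\log b|}$ balls of radius $s$.

The covering bound follows from the rules of construction. There are at most $C_*^g$ critical points of generation at most $g$, and each one of generation $g>27$ is within $2b^{g/1080}$ of one of earlier generation.

**(F2) Free and bound times** ([BY93, Proposition 1, Corollary 1]; [ACF, §§3.5–3.6]). Ignore the countably many orbits that meet $\mathcal C$. Each time along the orbit of a point of $\xi(I)$ is *free* or *bound*, and time $0$ is free. A free point with $|x|\ge d$ has a free image.

A free point $z$ with $|x|<d$ is a *free return*. It has a binding point $\zeta\in\mathcal C$, a *depth* $u=|z-\zeta|$ and a bound period $p$. The points $f^jz$ are bound for $0<j<p$, and $f^pz$ is free. The following hold, with (b)–(d) referring to a free return $z$.

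* (a) If $z$ and $f^nz$ are free, then $|Df^n(z)\tau|\ge d\exp(c_*n)$.
* (b) The slope and curvature of $W$ at $z$ are at most $C_*b$. Also $z=\zeta+Y\tau(\zeta)+Xe$ with $|X|\le Y^2$ (tangential position).
* (c) $\frac12(|\log u|-1)\le p\le5|\log u|$, and $|Df^j(z)\tau|\ge u\lambda^j$ for $0<j<p$.
* (d) Put $k=\lceil\log u/\log 5b\rceil$. For some $l\in[2k,3k]$, the angle between $\tau(z)$ and the most contracted direction of $Df^l(z)$ is at most $5u$ (correct splitting).

**(F3) The tower** ([BY00], [Yo]; [ACF, §4]). There are a compact set $\Omega\subset I$ and constants $C$ and $\theta<1$ with the following properties.

* (a) For every interval $\omega$, every $N$ and every Lipschitz $\varphi$,
$$\Big|\int_{\Omega\cap\omega}\big(\varphi(z_N(t))-\mu(\varphi)\big)\,dt\Big|\le C\theta^N\|\varphi\|_{\rm Lip}.$$
* (b) For every $n\ge C$ there are $n'\in[n,3n]$ and disjoint intervals $\omega\subset I$, of total length at least $1/C$, with $|\bigcup\omega\setminus\Omega|\le C\theta^n$. Each $z_{n'}(\omega)$ is a graph over $[0.3,0.8]$ of slope at most $1/10$, and $D_{n'}$ varies on $\omega$ by a factor at most $C$.

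Here is how this formulation is read off from the references. The set $\xi(\Omega)$ is a backward iterate of the Cantor set in which the horseshoe of [BY00] meets the arc of $W$ through $z^*$. For (a), replace $\Omega\cap\omega$ by a union of tower cylinders of depth $cN$, at an exponentially small cost, and apply the spectral gap of [Yo]. A period of the tower is harmless because $\mu$ is mixing.

For (b), the return time is integrable, so a definite fraction of $\Omega$ returns to the horseshoe at some common time in $[n,2n]$. The convex hulls of the corresponding cylinders are exponentially short. They are mapped with bounded distortion onto nearly horizontal curves crossing the horseshoe. Since $(a,b)$ is close to $(2,0)$, boundedly many further iterates map a definite part of each curve onto a graph over $[0.3,0.8]$. Finally, the $s$-neighbourhood of $\Omega$ has measure $|\Omega|+O(s^c)$. Indeed, the $k$th stage of its construction has at most $2^k$ components and approximates it with exponentially small error [BY00, Lemma 4].

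**Conventions.** Let $\mathcal E^L$ be the set of parameters with $b\ge1/L$ for which (F3) holds with $C=L$ and $\theta=1-1/L$. Constants $c,C,\theta$ may change from line to line and are uniform on each $\mathcal E^L$. We write $o_b(1)$ for a quantity that is as small as we wish once $b_0$ is small.

We work with a precision $\delta\to0$ and put
$$K=\delta^{-\sqrt\eta},\qquad\vartheta=\eta^{1/3},\qquad\rho=\delta^{\vartheta},\qquad j_0=\lceil\eta|\log\delta|\rceil.$$
We write $A\lesssim B$ if $A\le\delta^{-O(\eta)}B$ for small $\delta$. Constants implied by $O(\cdot)$ **in exponents** are absolute. For small $\eta$ and $b_0$ we therefore have
$$\delta^{-O(\eta)}\ll K^{1/8},\qquad K^{O(1)}\ll\rho^{-1},\qquad b^{j_0/2}\le\delta.$$
Also $\lambda^j\gtrsim\Lambda^j$ for $j\le10|\log\delta|$.

## 3. Estimates near critical orbits

The box $\mathcal B=\{|x|\le1+3b,\ |y|\le2b\}$ is mapped into its interior and contains $W$. On it, $\|Df\|\le5$.

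**Lemma 1.** *Let $z\in\mathcal B$.*

*(a) $\|Df^n(z)\|\le C\Lambda^n$.*

*(b) Suppose $\Delta_i\in\mathbb C^2$ satisfy $|\Delta_0|\le\epsilon_0$ and $|\Delta_{i+1}-Df(f^iz)\Delta_i|\le C|\Delta_i|^2+\epsilon_{i+1}$. If $S=\sum_{i\le j}\Lambda^{-i}\epsilon_i\le c\Lambda^{-j}$, then $|\Delta_i|\le C\Lambda^iS$ for $i\le j$.*

*Proof.* Let $\beta>1$ solve $q_a(\beta)=-\beta$. Then $\beta+q_a(x)=a(\beta^2-x^2)$ and $\beta-q_a(x)\ge ax^2$, so
$$|q_a'(x)|\sqrt{\beta^2-x^2}\le2\sqrt{\beta^2-q_a(x)^2}.$$
Since $a\le a_1<2$, the number $\beta$ is bounded away from $1$. Hence on $\mathcal B$ the derivative $Df$ expands the norm $|v_1|/\sqrt{\beta^2-x^2}+|v_2|/\sqrt b$ by at most $2+o_b(1)$. This gives (a).

Part (b) follows by induction from (a) and variation of constants, because $\sum_{k<i}\Lambda^{i-k}(\Lambda^kS)^2\le C(\Lambda^iS)^2$. ∎

For $\zeta\in\mathcal C$ put $\zeta_j=f^j\zeta$, $g_j=Df^j(\zeta)e$, $\tau_j=Df^j(\zeta)\tau$, and
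$$\Phi_j(X,Y,w)=f_{a+w,b}^j(\zeta+Y\tau_0+Xe).$$

**Lemma 2.** *For complex arguments with $\Lambda^j(|X|+|Y|^2+|w|)\le c$,*
$$|\Phi_j-\zeta_j-Y\tau_j|\le C\Lambda^j(|X|+|Y|^2+|w|).\tag{3.1}$$
*There are numbers $\bar a=a+o_b(1)$ and $\mathcal J\in[\frac14,\frac12]$ such that, at the origin,*
$$\partial_Y^2\Phi_j=-2\bar a\,g_j+O(b^{j/2}),\qquad\partial_w\Phi_j=\mathcal Jg_j+O(1.7^j).\tag{3.2}$$

*Proof.* For (3.1), apply Lemma 1(b) to $\Delta_i=\Phi_i-\zeta_i-Y\tau_i$.

Write $e=A_ig_i+B_i\tau_i$, so that
$$Df^k(\zeta_i)e=A_ig_{i+k}+B_i\tau_{i+k}.\tag{3.3}$$
We have $A_0=1$ and $B_0=0$. Since $|g_i\wedge\tau_i|\ge b^i/2$, we have $|B_i|\le2(5/b)^i$. Take $k=\lceil i/10\rceil$ in (3.3). For small $b$ the last term has norm at most $1$, so
$$|A_i|\le(5^k+1)\lambda^{-i}\le6(2/3)^i.$$
Because $Df\,e=(1,0)$ everywhere, differentiation at the origin gives
$$\partial_Y^2\Phi_j=-2a\sum_{i<j}(\tau_i)_1^2\,Df^{j-i}(\zeta_i)e,\qquad\partial_w\Phi_j=-\sum_{i<j}(\zeta_i)_1^2\,Df^{j-i}(\zeta_i)e.$$
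The first formula in (3.2) follows from (3.3) and (F1), with $\bar a=a\sum_{i\ge0}(\tau_i)_1^2A_i$. For the second, use (3.3) when $i\le j/2$ and Lemma 1(a) when $i>j/2$. This gives the formula with $\mathcal J=-\sum_{i\ge0}(\zeta_i)_1^2A_i$.

Finally, let $b\to0$ and then $a\to2$. Then $(\zeta_0)_1\to0$. For $i\ge1$ we have $(\zeta_i)_1^2\to1$ and $g_{i+1}\to(-4^i,0)$, so (3.3) with $k=1$ gives $A_i\to-4^{-i}$. By dominated convergence, $\mathcal J\to1/3$. ∎

**Lemma 3.** *Let $z$ be a free return of depth at most $u$, where $u\ge\delta$.*

*(a) $|Df^j(z)\tau|\lesssim u\Lambda^j+b^{j/2}$ for all $j\ge0$.*

*(b) Suppose the depth equals $u$ and $u<1/K$. Then $|Df^j(z)\tau|\gtrsim u\Lambda^j$ whenever $j\le p$ or $u^2\Lambda^j\le K^{-1/4}$.*

*(c) Let $\psi$ parametrize $W$ with $\psi(0)=z$ and $|\psi'(0)|=1$. If $j\ge j_0$ and $(|\psi''(0)|+\Lambda^{j/2})u\le1/K$, then $|(f^j\psi)''(0)|\gtrsim\Lambda^j$.*

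*Proof.* By Lemma 1(a), we may assume that $u$ is small. Let $u_0\le u$ be the depth. The point $z$ has coordinates $(X,Y)$ with $|Y|\le2u_0$ and $|X|\le Y^2$. Write $\tau(z)=Y'\tau_0+X'e$, so that $|Y'|=1+o_b(1)$. Put $\sigma=X'-2\bar aYY'$.

By (3.1) and Cauchy's estimates, $\partial_X^k\partial_Y^l\Phi_j=O(\Lambda^{j(k+l/2)})$ on a smaller domain of the same form. Taylor expansion of $\partial_X\Phi_j$ and $\partial_Y\Phi_j$ gives, when $u_0^2\Lambda^j\le c$,
$$Df^j(z)\tau=\sigma g_j+O(b^{j/2})+O\big((|\sigma|+u_0)\,u_0\Lambda^{3j/2}\big).\tag{3.4}$$

By (F2d), $|Df^l(z)\tau|\le5u_0\|Df^l(z)\|+b^{l/2}\le Cu_0\Lambda^l$. Take $j=\lfloor|\log u_0|/3\rfloor$, so that $l\le j<p$. Then
$$u_0\lambda^j\le|Df^j(z)\tau|\le Cu_0\Lambda^j,$$
and the errors in (3.4) are $o(|\sigma|+u_0)$. Consequently
$$u_0^{1+\eta}\le|\sigma|\le u_0^{1-\eta}.$$
In particular $|\sigma|,|X'|\lesssim u$.

(a) Use (3.4) as long as $u^2\Lambda^j\le c$, and Lemma 1(a) afterwards.

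(b) For $j<p$ use (F2c). For $j=p$ use also $\|Df^{-1}\|\le C$. For $j>p$ we have $b^{j/2}\le Cu^2$. The errors in (3.4) are then $\lesssim K^{-1/8}u\Lambda^j$, while $|\sigma g_j|\gtrsim u\Lambda^j$.

(c) We have $(f^j\psi)''=D^2f^j(\psi',\psi')+Df^j\psi''$. By (3.2) and the Cauchy bounds, the first term is $-2\bar aY'^2g_j$ with an error $\lesssim\Lambda^j/K$. By (a), the tangential part of $\psi''$ contributes $\lesssim\Lambda^j/K$. The normal part has length at most $C_*b$, and the Taylor expansions above give $\|Df^j(z)\|\le3|g_j|$. Since $|g_j|\gtrsim\Lambda^j$, the sum has norm at least $|g_j|$. ∎

## 4. Analytic charts on the unstable manifold

### Dividing an orbit into steps

Put $J=\lceil5\log K\rceil+1$ and $Q=K^{10}$, so that $K^3\le\Lambda^J\le K^4$. For $t\in I$ we construct an increasing sequence of *chain times*, starting at $0$. At a chain time $n$, write $v_i=Df^i(z_n)\tau(z_n)$, so that $|v_i|=D_{n+i}/D_n$.

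**Lemma 4.** *The chain can be chosen so that for each step $n\to n+j$ there is $u\in[\delta,1]$ with*
$$Q^{-1}u\Lambda^i\le|v_i|\le Q(u\Lambda^i+1)\quad(0\le i\le j),\qquad Q^{-1}\le u^2\Lambda^j\le Q,\qquad|v_j|\ge8.\tag{4.1}$$
*Either $u=1$, or $n$ is free and $u$ is the depth of a free return at a time $m\in[n,n+J)$. The chain can stop only at a free time $n$ for which some $m\in[n,n+J)$ is a free return of depth less than $\delta$.*

*Proof.* Call a free return *deep* if its depth is less than $1/K$. The other free returns have $p<J$. Suppose the chain has reached a free time $n$.

*Case 1: there is no deep return in $[n,n+J)$.* Go to the first free time $n+j\ge n+J$. Then $j<2J$. By (F2a) and (F2c), $|v_i|\ge d/K$ for all $i\le j$, and $|v_j|\ge8$. So (4.1) holds with $u=1$.

*Case 2: the first deep return is at $m\in[n,n+J)$ and has depth $u$.* If $u<\delta$, stop. Otherwise let $j_1$ be the least integer with $u^2\Lambda^{j_1}\ge K^{-1/2}$. Let $m^+$ be the first free time at or after $m+j_1$. We claim that Lemma 3(b) applies throughout $[m,m^+]$.

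If $p\ge j_1$, then $m^+=m+p$ and the claim is clear. Otherwise, consider any free return $m'\in[m+p,m+j_1)$, of depth $u'$. Lemma 3(a) and (b) at $m$ give $D_{m'+j_0}/D_{m'}\gtrsim1$. Lemma 3(a) at $m'$ gives $D_{m'+j_0}/D_{m'}\lesssim\max(u',\delta)$. Hence $u'\gtrsim1$, and its bound period $p'$ satisfies $\Lambda^{p'}\lesssim1$. Therefore $u^2\Lambda^{m^+-m}\le K^{-1/4}$, which proves the claim.

We thus have
$$u\Lambda^k\lesssim D_{m+k}/D_m\lesssim u\Lambda^k+1\quad(0\le k\le m^+-m),\qquad d\le D_m/D_n\le C\Lambda^J.$$
Let the next chain time be the least integer at or after $m+j_1$ that is congruent to $m^+$ modulo $J$. Since $u\Lambda^{j_1}\ge K^{1/2}$, this step satisfies (4.1) with the depth $u$. Continue to $m^+$ in steps of length $J$. For these steps $\Lambda^i\lesssim|v_i|\lesssim\Lambda^i$, so (4.1) holds with $u=1$. ∎

Call $t$ **$(\delta,N)$-good** if it has a chain time greater than $N$.

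### Charts that persist under perturbation

A *perturbation* consists of two families.

* Maps $f_w=f_{a+\dot aw,\,b+\dot bw}$, where $\dot a,\dot b\in[-1,1]$.
* Curves $\gamma_w(t)$ with $\gamma_0=\xi$. They are holomorphic and bounded by $2$ on $\{|w|<w_0,\ |t|<3t_0\}$, for a fixed $w_0>0$, and real for real arguments.

The maps $f_w$ need not be Benedicks–Carleson maps. Put $z_n(w,t)=f_w^n\gamma_w(t)$ and
$$M=Q^7,\qquad\ell=Q^{-12},\qquad\varepsilon=(\delta\ell)^2.$$

**Lemma 5.** *Let $n$ be a chain time of $t$. There is a holomorphic function $T$ on $\{|w|<\varepsilon,\ |s|<\ell\}$, real for real arguments and injective in $s$, with $T(0,0)=t$ and $c10^{-n}\le|\partial_sT|\le C$, such that*
$$z_n(w,T(w,s))=z_n(t)+s\tau+h(w,s)\tau^\perp,\qquad|\partial_s^2h|\le M,\quad|\partial_wh|\le M.$$
*Here $\tau=\tau(z_n(t))$.*

*Suppose that $i\le2J$, or that $n+i$ does not exceed the next chain time. Then $Z_i(w,s)=z_{n+i}(w,T(w,s))$ satisfies*
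$$Z_i=z_{n+i}(t)+sv_i+O\big(M\Lambda^i(|s|^2+|w|)\big),\qquad|Z_i|\le3,\tag{4.2}$$
*wherever $M\Lambda^i(|s|^2+|w|)\le c$.*

*Proof.* At $n=0$, the implicit function theorem gives $T$. Suppose $T$ exists at time $n$.

To prove (4.2), apply Lemma 1(b) to $\Delta_k=Z_k-z_{n+k}(t)-sv_k$. We may take
$$\epsilon_0=M(|s|^2+|w|),\qquad\epsilon_{k+1}=C(|s|^2|v_k|^2+|w|).$$
The upper bounds in (4.1) give $\sum_{k\le i}\Lambda^{-k}|v_k|^2\le CQ^3\le M$. When $i\le2J$, these upper bounds hold with $u=1$ by Lemma 1(a). The same sum shows that $|sv_i|$ is small, and (4.2) follows.

Now let $n+j$ be the next chain time. By (4.1), $\Lambda^j\le Q^3|v_j|^2$ and $\Lambda^j\varepsilon\le Q\ell^2$. So on $|s|<8\ell/|v_j|$ the error in (4.2) is at most $CMQ^3\ell^2\le\ell/Q$. By Cauchy's estimate, on the disc of half this radius,
$$|\partial_sZ_i-v_i|\le|v_j|/Q,\qquad|\partial_sZ_i|\le3Q^2|v_j|\qquad(i\le j).$$
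The tangential coordinate of $Z_j$ is $\tilde s=|v_j|s+O(\ell/Q)$. By Rouché's theorem, it can be inverted on $|\tilde s|<\ell$. This defines the new functions $\tilde T$ and $\tilde h$. The bounds on $\partial_sT$ persist because $4\le|v_j|/2\le|\partial_s\tilde s|\le10^j$.

To estimate $\tilde h$, put $P_i=\partial_sZ_i\wedge\partial_s^2Z_i$ and $P_i^*=\partial_sZ_i\wedge\partial_wZ_i$. Since $|\det Df_w|\le1/2$,
$$|P_{i+1}|\le\tfrac12|P_i|+C|\partial_sZ_i|^3,\qquad|P^*_{i+1}|\le\tfrac12|P^*_i|+C|\partial_sZ_i|.$$
At the two ends of the step,
$$P_0=\partial_s^2h,\quad P_0^*=\partial_wh,\quad P_j=(\partial_s\tilde s)^3\partial_{\tilde s}^2\tilde h,\quad P_j^*=\partial_s\tilde s\,\partial_w\tilde h.$$
Both derivatives of $\tilde h$ are therefore at most $M/4+CQ^6\le M$. ∎

### Arcs and folds

In the spirit of the normalization in [BeS], define
$$R_N(t)=\sup\{R\le t_0:\ |z_N|\le3\text{ on the complex disc }D(t,R)\}.$$
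This function is positive and $1$-Lipschitz. The *chart at $t$* is the map $s\mapsto z_N(t+R_N(t)s)$. Its derivatives of each order are bounded by absolute constants on $|s|\le1/2$.

Let $\mathcal P=\bigcup_{0\le k\le4|\log\delta|}f^k\mathcal C$. By (F1) with $s=\delta^5$ and Lemma 1(a),
$$\mathcal P\text{ is covered by }\lesssim1\text{ balls of radius }\delta.\tag{4.3}$$

**Proposition 6.** *Let $N\ge1$ and $R=R_N(t)$.*

*(a) The set of $t\in I$ that are not $(\delta,N)$-good has measure at most $N\delta/\rho$.*

*(b) If $t$ is $(\delta,N)$-good, then*
$$R|z_N'|\ge\rho\min\{1,\operatorname{dist}(z_N,\mathcal P)\},\qquad R|z_N'|+R^2|z_N''|\ge\rho.$$

*(c) If $t$ is $(\delta,N)$-good and $N\ge|\log\delta|^3$, then $R\le\delta$.*

*Proof.* We have $|\partial_sT(0,0)|=1/D_n$. So Koebe's one-quarter theorem and (4.2) give, for $i$ as in Lemma 5,
$$R_{n+i}\ge\ell\Lambda^{-i/2}/(4D_n).\tag{4.4}$$
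If $m$ is a return as in Lemma 4, then $D_m\ge dD_n$. Hence, in the same range of times,
$$R_{m+k}\ge K^{-O(1)}\Lambda^{-k/2}/D_m.\tag{4.5}$$
In particular $\psi(s)=z_m(t+s/D_m)$ satisfies $|\psi''(0)|\le K^{O(1)}$.

(a) If $t$ is not good, its chain stops because of a return $m<N+J$ of depth less than $\delta$. Write $z$ and $R$ for $z_{m+j_0}$ and $R_{m+j_0}$. Lemma 3(a) and (c) with $u=\delta$ give $|z'|\lesssim\delta D_m$ and $|z''|\gtrsim D_m^2$. Since $R^2|z''|\le6$, we also have $RD_m\lesssim1$. With (4.5), this puts $t$ in the set
$$A_m=\{t\in I:\ R^2|z''|\ge K^{-O(1)},\ R|z'|\le K\delta\}.$$
Around any $t\in A_m$ there is an interval of radius $K^{-O(1)}R(t)$ on which one component of $z''$ has modulus at least $K^{-O(1)}R(t)^{-2}$. The corresponding component of $z'$ is monotone there. Thus $A_m$ occupies a proportion at most $K^{O(1)}\delta$ of that interval. A covering with bounded overlap gives $|A_m|\le K^{O(1)}\delta$. Sum over $m$.

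(b) Let $N=n+i$ lie in the step starting at $n$. If this step has $u=1$, or if $N\le m$, then $R|z_N'|\ge K^{-O(1)}$. This follows from (4.4), using (4.1) in the first case and $|v_i|\ge d/K$ in the second.

Otherwise write $N=m+k$, so that $k\le4|\log\delta|$. By (4.1) and (4.4),
$$R|z_N'|\ge K^{-O(1)}u\Lambda^{k/2}.$$
If $u\Lambda^{k/2}\le c$, then (3.1) gives $|z_N-\zeta_k|\le Cu\Lambda^{k/2}$. This proves the first inequality.

It also proves the second, unless $u\Lambda^{k/2}$ is smaller than a large fixed power of $1/K$. In that case Lemma 3(c) applies with $j=k'=\max(k,j_0)$. Let $\bar R\le R$ be the right side of (4.5). The map $f^{k'-k}$ has $C^2$ norm $\lesssim1$ on $\mathcal B$, so
$$K^{-O(1)}\le\bar R^2|z_{m+k'}''|\lesssim(\bar R|z_N'|)^2+\bar R^2|z_N''|.$$
This gives the second inequality.

(c) Each step has length $O(|\log\delta|)$ and expands by at least $8$. Hence $D_N\ge c\,8^{c|\log\delta|^2}\delta/Q$, while $R\le3/D_N$. ∎

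## 5. The upper bound

In this section $\chi\ge0$ is a Lipschitz function on $\mathbb R$ supported in $I$.

**Proposition 7.** *For every perturbation, every small real $w$ and every $N\ge1$,*
$$\Big|\int\chi(t)\big[\varphi(z_N(w,t))-\varphi(z_N(t))\big]dt\Big|\le CN^2|w|^{1/2-\vartheta}\|\chi\|_{\rm Lip}\|\varphi\|_{\rm Lip}.$$

*Proof.* We may assume that both norms are at most $1$ and that $0\le\varphi\le1$. We match points of the two curves by moving orthogonally to the curve as $w$ varies:
$$\frac{dt}{dw}=-\frac{\langle\partial_wz_N,\partial_tz_N\rangle}{|\partial_tz_N|^2}.$$
Let $\mathcal H$ be the solution map from time $0$ to time $w$. It is injective and increasing on its domain. The matching does not depend on $\delta$ or on how the curves are parametrized.

Suppose $t$ is $(\delta,N)$-good, and write $N=n+i$ inside a step. Use the coordinates of Lemma 5, rescaled by $w=\varepsilon\hat w$ and $s=\delta\ell\hat s$. Since $|v_i|\ge\delta\Lambda^i/Q$, estimate (4.2) gives
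$$\frac{Z_i-z_N(t)}{\delta\ell|v_i|}=\hat s\,\frac{v_i}{|v_i|}+O(1/Q)$$
on the complex unit bidisc. In these coordinates, the right side of the differential equation is therefore bounded in $C^1$ on the real half-size square. For $|\hat w|\le c$ the solution starting at $0$ exists. Its displacement and the logarithm of its Jacobian are $O(|\hat w|)$.

The functions $T$ and $Z_i$ are bounded and holomorphic on the bidisc. The function $\log|\partial_sT|$ is pluriharmonic and bounded by $CN$. Interior gradient estimates now give, when $N|w|\le c\varepsilon$,
$$|\mathcal Ht-t|+|z_N(w,\mathcal Ht)-z_N(t)|+|\mathcal H'(t)-1|\le CN|w|/\varepsilon.\tag{5.1}$$

Fix a small $\delta_0$ and put $\delta_k=2^{-k}\delta_0$. The corresponding $\varepsilon$ is at least $\delta_k^{2+\vartheta}$. Let $k(t)$ be the least $k$ for which $t$ is $(\delta_k,N)$-good. Proposition 6(a) gives $|\{k(t)\ge k\}|\le CN\delta_k^{1-\vartheta}$.

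Change variables by $\mathcal H$ on the set where (5.1) applies with $\delta=\delta_{k(t)}$, and discard the rest. Since $\chi\varphi\ge0$,
$$\int\chi\,\varphi(z_N(w,\cdot))\ge\int\chi\,\varphi(z_N)-CN^2\sum_k\delta_k^{1-\vartheta}\min\{1,|w|\delta_k^{-2-\vartheta}\}.$$
Splitting at $\delta_k=|w|^{1/2}$ shows that the sum is $O(|w|^{1/2-\vartheta})$. The opposite inequality follows on replacing $\varphi$ by $1-\varphi$. ∎

Next we extend (F3a) from the Cantor set $\Omega$ to all of $I$.

**Proposition 8.** *There is $\theta<1$ such that*
$$\Big|\int\chi\,\varphi(z_N)\,dt-\mu(\varphi)\int\chi\,dt\Big|\le C\theta^N\|\chi\|_{\rm Lip}\|\varphi\|_{\rm Lip}.$$
*Consequently, after increasing $\theta$, we have $\big|\int_I\varphi(z_N)\,dt-|I|\mu(\varphi)\big|\le C\theta^N\|\varphi\|_{\rm Lip}$.*

*Proof.* We find an arc of $W$ that nearly coincides with $\xi(I)$ and comes almost entirely from $\Omega$.

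Take $n$ large and $\delta=\theta^n$, with $\theta$ from (F3). Take the intervals $\omega$ and the time $n'$ from (F3b). Each arc $z_{n'}(\omega)$ crosses $W^s_{\rm loc}(z^*)$ uniformly transversally, at a point $z_{n'}(t_\omega)$. Let $\omega'\subset\omega$ be the interval with centre $t_\omega$ and length $\rho^6|\omega|$.

The intervals $\omega'$ have total length at least $c\rho^6$. By (F3b) and Proposition 6(a), we can fix one of them in which all but a proportion $\delta^{1/2}$ of the points are $(\delta,n')$-good and belong to $\Omega$.

On $\omega$, the speed $D_{n'}$ is comparable to $1/|\omega|$. Let $t\in\omega'$ be good, and write $R_{n'}(t)=\sigma|\omega|$. If $\sigma$ is small, the chart at $t$ has first derivative $O(\sigma)$ on $[-1,1]$. Its third derivative is bounded near $0$, so its second derivative at $0$ is $O(\sqrt\sigma)$. Proposition 6(b) forces $\sigma\ge c\rho^2$. Hence $R_{n'}(t_\omega)\ge c\rho^2|\omega|$.

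Put $z^\circ=z_{n'}(t_\omega)$. Define a linear form $\pi$ by $\nu^{-j}Df^j(z^\circ)v\to\pi(v)\xi'(0)$. The convergence has rate $O(b^j)$, and the kernel of $\pi$ is the stable direction. For bounded $v\in\mathbb C^2$,
$$f^k(z^\circ+\nu^{-k}v)=\xi(\pi(v))+O(|\nu|^{-k/2}).$$
Indeed, after $j=\lfloor k/2\rfloor$ iterates the point is within $O(|\nu|^{-k})$ of $\xi(\nu^{j-k}\pi(v))$. The remaining iterates expand this error by $O(|\nu|^{k-j})$.

Choose $k$ with $|\nu|^{-k}$ comparable to $\rho^7$, and put $\beta=\nu^{-k}/\pi(z'_{n'}(t_\omega))$. Then $|\beta|$ is comparable to $\rho^7|\omega|$. The curve
$$\gamma(s)=z_{n'+k}(t_\omega+\beta s)$$
satisfies $|\gamma-\xi|\le C\rho^3$ on $|s|<3t_0$. All but a proportion $\rho$ of $t_\omega+\beta I$ lies in $\Omega$.

Normalize both norms to $1$. Write $\chi$ as a signed integral of indicator functions of intervals. Then (F3a) gives
$$\int\chi\,\varphi(f^N\gamma)=\mu(\varphi)\int\chi+O(\rho+\theta^N/|\beta|),\qquad\text{where }|\beta|\ge c\rho^75^{-3n}.$$
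Apply Proposition 7 with $f_w=f$ and $\gamma_w=\xi+w\rho^{-2}(\gamma-\xi)$, at $w=\rho^2$. It lets us replace $\gamma$ by $\xi$ at a cost $O(N^2\rho^{1/2})$. Taking $n=\lfloor cN\rfloor$ with $c$ small proves the first assertion. For the second, approximate the indicator function of $I$ by Lipschitz functions. ∎

**Proof of Theorem A(1).** Take two nearby parameters in $\mathcal E^L$, at distance $w$. Join them by a segment, and let $\gamma_w$ be the parametrization $\xi$ of the perturbed map. Fix $\chi$ with integral one. Apply Proposition 7, and apply Proposition 8 at both parameters. The two averages of $\varphi$ differ by at most
$$C(N^2w^{1/2-\vartheta}+\theta^N)\|\varphi\|_{\rm Lip}.$$
Take $N=\lceil C|\log w|\rceil$, and choose $\eta$ so that $\vartheta<\kappa$. ∎

## 6. The lower bound

Fix $b$ and write $\mu_a=\mu_{a,b}$. By Proposition 8, this family is measurable on $E_b$. From now on observables depend only on $x$. Put
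$$\|m\|_{-r}=\sup\{|m(\varphi)|:\|\varphi\|_{C^r([-2,2])}\le1\},\qquad B(x,s)=[x-s,x+s].$$

**Proposition 9.** *Let $r\ge1$. For almost every $a_*\in E_b$ there is a sequence $\varepsilon_n\to0$ such that*
$$\|\mu_a-\mu_{a_*}\|_{-r}\ge\varepsilon_n^{\,1/2+12(20r+24)\vartheta}$$
*for a set of $a\in E_b\cap B(a_*,\varepsilon_n)$ of measure $(1-o(1))\,2\varepsilon_n$.*

*Proof.* Almost every $a_*$ belongs to some slice $E^L=\{a:(a,b)\in\mathcal E^L\}$ that has outer density one at $a_*$. The set in the statement is measurable, so it suffices to estimate its outer measure. For large $n$, put
$$\delta=2^{-n},\qquad\alpha=\rho^{12},\qquad H=\alpha^{10},\qquad h=\alpha^{20}.$$
Steps 1–3 apply to every $a\in E^L\cap B(a_*,\delta)$ and every $N\in[n^3,4n^3]$. We write $R=R_N$, and "good" means $(\delta,N)$-good. By Proposition 6, the points of $I$ that are not good have measure at most $\delta^{0.9}$, and $R\le\delta$ at good points.

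**Step 1: avoiding vertical tangents.** Let $k=\lceil|\log\delta|/(2|\log b|)\rceil$ and $\mathcal D=f_{a_*,b}^k(\mathcal B)$. Then $10^k\lesssim1$, and $\mathcal D$ has area at most $\delta^{1/2}$.

The unstable manifold $W$ of $f_{a,b}$ lies in $\mathcal D$. Indeed, $W$ stays at distance at least $b/2$ from $\partial\mathcal B$. The backward orbits of a point of $W$ under the two maps differ by at most $C\delta(10/b)^k\lesssim\delta^{1/2}$ during $k$ steps.

The boundary of $\mathcal D$ consists of four polynomial arcs of degree at most $2^k$ and total length at most $C5^k$. Let $V$ be the set of $x$-coordinates of its corners and of its points where $|dx|\le\rho^4|dy|$. Then $V$ is a union of $\lesssim1$ intervals of total length $\lesssim\rho^4$. It does not depend on $a$.

Over an interval of length $2\rho^4$ that misses $V$, the region $\mathcal D$ is a disjoint union of strips bounded by $\rho^{-4}$-Lipschitz graphs. A strip that has thickness $s$ somewhere has area at least $c\rho^4s^2$. So all strips have thickness at most $\delta^{1/5}$. Any two points of an arc of $W$ lying over this interval therefore satisfy
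$$|\Delta y|\le\rho^{-4}|\Delta x|+\delta^{1/5}.$$
Apply this to the points $s=0$ and $s=\delta^{1/10}$ of the chart at $t$. We obtain
$$R|z_N'|\le2\rho^{-4}R|x_N'|+\delta^{1/11}\qquad\text{if }\operatorname{dist}(x_N(t),V)\ge\rho^4.\tag{6.1}$$

If $t$ is good, Proposition 6(b) shows that its chart has speed at least $\rho^7/8$ at $s=0$ or at $s=\rho^6$. Away from $V$, (6.1) shows that its horizontal speed there is at least $c\rho^{11}$. Taylor's formula then gives
$$R|x_N'|+R^2|x_N''|\ge\alpha\qquad\text{if $t$ is good and }\operatorname{dist}(x_N(t),V)\ge2\rho^4.\tag{6.2}$$

**Step 2: the spike measure.** Call $t\in I$ a *tip* if $x_N'(t)=0$ and $R^2|x_N''(t)|\ge\alpha/4$. A tip is the only stationary point of $x_N$ within distance $c\alpha R(t)$. Hence the intervals $B(t,\alpha^2R(t))$ around distinct tips are disjoint. Define
$$\mathfrak s=\sum_{\text{tips }t}R(t)\,\mathrm{Dirac}_{x_N(t)}.$$
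Its total mass is at most $C\alpha^{-2}$. We claim that there is a union $S_a$ of $\lesssim1$ intervals of length $h$ such that
$$\mathfrak s\big(\{x:\operatorname{dist}(x,V)\ge2\rho^4\}\setminus S_a\big)\le\delta^{0.8}.\tag{6.3}$$

Consider first the tips with no good point within distance $\delta^{1/11}R(t)$. These neighbourhoods are disjoint, and at least half of each lies in $I$. So such tips have total weight at most $\delta^{0.9-1/11}\le\delta^{0.8}$.

For any other tip over the set in (6.3), the nearby good point has $R|x_N'|\le C\delta^{1/11}$. By (6.1) and Proposition 6(b), the image of the tip is within $\delta^{1/12}\ll h$ of $\mathcal P$. Now (4.3) proves the claim.

**Step 3: a test function that detects spikes.** Let $\operatorname{dist}(x_0,V)\ge3\rho^4$ and $Y=B(x_0,2H)$. Call a component of $x_N^{-1}(Y)\subset\mathbb R$ *regular* if it lies in $I$ and contains a point with $R|x_N'|\ge\alpha^4$.

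In the chart at such a point, $x_N$ is univalent with bounded distortion on a disc of radius $c\alpha^4$. The image contains $D(x_0,c\alpha^8)$. Thus a regular component $\omega$ maps diffeomorphically onto $Y$. The density of $(x_N)_*(dt|_\omega)$ extends holomorphically to $D(x_0,c\alpha^8)$ and is $O(|\omega|/H)$ there.

Let $\Sigma(x_0)$ be $I\cap x_N^{-1}(Y)$ with the regular components removed. We claim that
$$|\Sigma(x_0)|\le C\alpha^{9/2}\,\mathfrak s(B(x_0,\alpha^6))+\delta^{0.8}.\tag{6.4}$$
Let $t\in\Sigma(x_0)$ be good and at distance more than $\delta$ from $\partial I$. Then $R|x_N'|<\alpha^4$, so (6.2) gives $R^2|x_N''|\ge\alpha/2$. There is therefore a tip $t'$ within $C\alpha^3R(t)$ of $t$, and $x_N(t')\in B(x_0,\alpha^6)$. On $B(t',\alpha^2R(t'))$, the bound on the second derivative shows that $x_N^{-1}(Y)$ has measure at most $C(H/\alpha)^{1/2}R(t')$. Summing over tips proves (6.4).

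Fix a smooth $F\ge0$ supported in $[-3,3]$ and equal to $1$ on $[-2,2]$. Fix a smooth $G$ supported in $[-1,1]$, with integral one, whose moments of orders $1,\dots,k_0$ vanish, where $k_0=\lceil1/\vartheta\rceil$. Write $F_h=h^{-1}F(\cdot/h)$ and $G_H=H^{-1}G(\cdot/H)$, and put
$$\varphi_{x_0}(x)=(F_h-F_h*G_H)(x-x_0).$$
This function is supported in $Y$ and is orthogonal to polynomials of degree at most $k_0$. Also
$$\|\varphi_{x_0}\|_{C^r}\le C_rh^{-r-1},\qquad|F_h*G_H|\le C/H.$$

Expand the densities of the regular components in Taylor series at $x_0$. Their total contribution to $\int_I\varphi_{x_0}(x_N)\,dt$ is at most $Ch^{-1}(H/\alpha^8)^{k_0}\le\delta$. So Proposition 8 gives
$$|I|\,\mu_a(\varphi_{x_0})=\int_{\Sigma(x_0)}\varphi_{x_0}(x_N)\,dt+O(\delta).$$
With (6.4), this yields
$$|\mu_a(\varphi_{x_0})|\le Ch^{-1}\mathfrak s(B(x_0,\alpha^6))+\delta^{0.7}.\tag{6.5}$$

For a lower bound, let $t$ be a tip with $x_N(t)\in B(x_0,h)$. The set $I\cap B(t,c\sqrt h\,R(t))$ lies in $\Sigma(x_0)$, and $F_h(x_N-x_0)=1/h$ on it. Elsewhere $F_h\ge0$. The term $F_h*G_H$ contributes at most $C|\Sigma(x_0)|/H$. Hence
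$$\mu_a(\varphi_{x_0})\ge c\alpha^{-10}\,\mathfrak s(B(x_0,h))-\alpha^{-6}\,\mathfrak s(B(x_0,\alpha^6))-\delta^{0.7}.\tag{6.6}$$

**Step 4: a heavy spike that moves.** Consider graphs in $\mathcal B$ over $[0.3,0.8]$ with slope at most $1/10$. The image of such a graph contains a graph over $[-0.2,0.8]$ with the same slope bound. This operation expands $x$ by a factor between $1$ and $4$. It contracts vertical distances between graphs by the factor $b$. Its fixed graph $y=y_a(x)$ is the arc of $W$ through $z^*$. The function $y_a(x)$ is holomorphic and bounded by $2b$ on a fixed complex neighbourhood in $(a,x)$, so its derivatives are $o_b(1)$.

Let $\zeta$ be the critical point of $f_{a_*,b}$ on this arc. Since $(g_{n+1})_2=b(g_n)_1$, (F1) gives $|(g_n)_1|\ge\lambda^{n-1}/2$ for infinitely many $n$. We use only these $n$. Put
$$a=a_*+\Lambda^{-n}w,\qquad x=(\zeta)_1+\Lambda^{-n/2}s,\qquad\Psi(w,s)=\big(f_{a,b}^n(x,y_a(x))\big)_1.$$
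By Lemma 2, $\Psi$ is holomorphic and bounded on a fixed bidisc. At the origin,
$$|\partial_s\Psi|\le\delta,\qquad|\partial_s^2\Psi|\gtrsim1,\qquad|\partial_w\Psi|\gtrsim1.$$
Here the derivatives of $y_a$ only change the coefficients of $g_n$ in (3.2) by $o_b(1)$.

For real $|w|\le\rho$, the implicit function theorem gives a stationary point $s(w)$ of $\Psi(w,\cdot)$ with $|s(w)|\lesssim\rho$. The stationary value $\hat x(w)=\Psi(w,s(w))$ is monotone in $w$, with $|\hat x'|\gtrsim1$.

Let $S_*$ be the set from Step 2 for $a=a_*$ and $N=n^3$. The $4\rho^4$-neighbourhood of $V\cup S_*$ has measure $\lesssim\rho^4$. So a proportion $1-o(1)$ of the points $w\in[-\rho,\rho]$ satisfy
$$\operatorname{dist}(\hat x(w),V\cup S_*)\ge4\rho^4.\tag{6.7}$$
Put $\varepsilon_n=\rho\Lambda^{-n}\le\delta$. It remains to prove the stated bound for each $a\in E^L\cap B(a_*,\varepsilon_n)$ that satisfies (6.7). Fix such an $a$, and write $\hat x=\hat x(w)$.

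Apply (F3b) to $f_{a,b}$ to get intervals $\omega$ and a time $n'\in[n^3,3n^3]$. Iterate $k_1=\lceil\eta n\rceil$ more times, and put $N=n'+k_1+n$. Part of each $z_{n'+k_1}(\omega)$ is a graph over $[-0.2,0.8]$ within $b^{k_1}\le\delta^3$ of $y_a$. The portion with $|s-s(w)|\le\alpha^6$ comes from an interval $\omega'\subset\omega$ with
$$|\omega'|\ge c\,4^{-k_1}\alpha^6\Lambda^{-n/2}|\omega|\gtrsim\alpha^6\delta^{1/2}|\omega|.$$

On $\omega'$, Lemma 1(a) gives $x_N=\Psi(w,s)+O(\delta)$. Throughout this range, $\Psi-\hat x=O(\alpha^{12})$. At the two endpoints, $\Psi-\hat x$ has the same sign and modulus $\gtrsim\alpha^{12}$. Thus $x_N(\omega')\subset B(\hat x,2H)$, and $x_N$ has a stationary point in $\omega'$. It follows that $\omega'\subset\Sigma(\hat x)$. Summing over $\omega$ and using (6.4), we get
$$\mathfrak s(B(\hat x,\alpha^6))\ge\alpha^2\delta^{1/2}.\tag{6.8}$$

**Step 5: choosing the centre.** Put $Y_k=B(\hat x,(2k+1)\alpha^6)$ for $0\le k\le n$. All these intervals lie within $\rho^4$ of $\hat x$. By (6.8), the bound $\mathfrak s(\mathbb R)\le C\alpha^{-2}$, and $2^n=1/\delta$, some $k<n$ satisfies
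$$\mathfrak s(Y_{k+1})\le2\,\mathfrak s(Y_k).$$
By (6.3), there is $x_0\in Y_k$ with $\mathfrak s(B(x_0,h))\gtrsim\mathfrak s(Y_k)$. Since $B(x_0,\alpha^6)\subset Y_{k+1}$, the first term in (6.6) dominates, and
$$\mu_a(\varphi_{x_0})\ge\mathfrak s(Y_k)\ge\alpha^2\delta^{1/2}.$$
On the other hand, $\operatorname{dist}(x_0,V\cup S_*)\ge3\rho^4$. So (6.3) and (6.5), applied at $a_*$, give $|\mu_{a_*}(\varphi_{x_0})|\le2\delta^{0.7}$. Dividing by $\|\varphi_{x_0}\|_{C^r}$, we obtain
$$\|\mu_a-\mu_{a_*}\|_{-r}\ge\alpha^{20r+24}\delta^{1/2}.$$
Since $\alpha=\delta^{12\vartheta}$ and $\delta\ge\varepsilon_n$, this proves the proposition. ∎

## 7. From norms to a single observable

**Lemma 10.** *Let $(m_a)_{a\in E}$ be a measurable family of probability measures on $[-2,2]$, with $E$ bounded. Suppose that for almost every $a\in E$ there are $\varepsilon_n\to0$ such that $\|m_{a'}-m_a\|_{-(r+2)}\ge\varepsilon_n^\gamma$ for a set of $a'\in E\cap B(a,\varepsilon_n)$ of measure $(1-o(1))\,2\varepsilon_n$.*

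*Let $\gamma'>\gamma$, and let $\mathcal G$ be the set of continuous $\varphi$ for which $a\mapsto m_a(\varphi)$ is $\gamma'$-rough. Then $\mathcal G$ is a countable intersection of $C^0$-open sets, and $\mathcal G\cap C^r$ is dense in $C^r$.*

*Proof.* Let $P(a,\varepsilon,\varphi)$ be the proportion of $a'\in B(a,\varepsilon)$ that lie in $E$ and satisfy $|(m_{a'}-m_a)(\varphi)|>|a'-a|^{\gamma'}$. Put
$$A_k(\varphi)=\{a\in E:\ P(a,\varepsilon,\varphi)>1-1/k\text{ for some rational }0<\varepsilon<1/k\}.$$
By Fatou's lemma, both $P$ and $|A_k|$ are lower semicontinuous in $\varphi\in C^0$. The sets $A_k$ decrease with $k$, so
$$\mathcal G=\bigcap_k\{\varphi:|A_k(\varphi)|>|E|-1/k\}.$$

For density, fix $\psi\in C^r$ and $s>0$. Take independent standard Gaussian variables $G_k,G_k'$ and put
$$\varphi=\psi+s\sum_{k\ge0}(1+k)^{-r-2}(G_k\cos kx+G_k'\sin kx).$$
The series converges in $C^r$ almost surely. For a signed measure $m$ on $[-2,2]$, the variable $m(\varphi)$ is Gaussian. Its standard deviation is comparable to $s$ times the $H^{-r-2}$ norm of $m$ on the circle, so it is at least $cs\|m\|_{-(r+2)}$.

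For $a'$ as in the hypothesis, the probability that $|(m_{a'}-m_a)(\varphi)|\le\varepsilon_n^{\gamma'}$ is therefore $O(\varepsilon_n^{\gamma'-\gamma}/s)$. Hence $P(a,\varepsilon_n,\varphi)\to1$ in probability, and almost surely along a subsequence. By Fubini's theorem, $\varphi\in\mathcal G$ almost surely. Let $s\to0$. ∎

**Proof of Theorem A(2).** Choose $\eta$ so that $12(20(r+2)+24)\vartheta<\kappa$. Apply Proposition 9 with $r+2$ in place of $r$. Then apply Lemma 10 to the $x$-marginals of the measures $\mu_{a,b}$. ∎

## 8. Proof of Theorem B

This section uses only Lemma 10 from the preceding ones. Let $q=q_a$ act on $[-1,1]$, and put $c_k=q^k(0)$ and $D_k=(q^k)'(1)$. A *lap* is a maximal interval of monotonicity. For almost every $a\in E$ the following hold, with constants depending on $a$.

* $|D_k|$ grows exponentially, and $|c_k|\ge ck^{-2}$ [AM].
* $\mathcal J=-\sum_{k\ge1}c_k^2/D_k$ is nonzero [Ts].
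* The laps of $q^k$ have length at most $C\theta^k$, with $\theta<1$ [NS].
* $|q^{-k}A|\le C|A|^{1/2}$ for all $k$ and all measurable $A$ [NvS].
* $\mu_a$ is the Cesàro limit of the images of normalized Lebesgue measure, and its density is bounded below near $0$ [Ke].

As in §6, we work in a set $E^L$ on which these constants are uniform, near a point $a_*\in E^L$ of outer density one.

**Old laps.** Let $N>n^2$. Call a lap of $q^N$ *old* if one of its endpoints is $\pm1$, or is mapped to $0$ by $q^{N-k}$ for some $k>n^2$. In the second case, $q^{N-k}$ maps the lap into $B(0,C\theta^k)$. So the old laps have total length $O(\theta^{n^2/2})$, uniformly in $N$. The image of any other lap has both endpoints in $\{c_1,\dots,c_{n^2}\}$.

**Positivity.** We use the classical Herglotz property of inverse branches, familiar from Epstein's work on renormalization. Let $g$ be the inverse of $q^N$ on a lap, defined on the interior $U$ of its image, and let $p=|g'|$. Since $g$ is a composition of maps $\pm\sqrt{(1-y)/a}$, one of $\pm g$ extends to a self-map of the upper half-plane. The Nevanlinna representation gives
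$$p(y)=A+\int_{\mathbb R\setminus U}\frac{dm(t)}{(t-y)^2},\qquad A\ge0,\quad m\ge0.$$
Differentiate and apply Jensen's inequality. For $k\ge1$ we get
$$\Big(\frac{p''}{6p}\Big)^k\le\frac{p^{(2k)}}{(2k+1)!\,p}\le\operatorname{dist}(y,\partial U)^{-2k}.\tag{8.1}$$
Also $p''/p\ge Sg\ge0$, where $S$ is the Schwarzian derivative.

**A moving spike.** Let $D_k$ now refer to $a_*$. Take one of the infinitely many $n$ with $|D_n|=\max_{k\le n}|D_k|$. Fix $\vartheta\in(0,1)$ and put
$$\delta=|D_n|^{-1},\qquad\varepsilon_n=n^{-5}\delta,\qquad h=\delta^\vartheta.$$
For $|a-a_*|,|x-1|\le\varepsilon_n$, the differences $\Delta_k=q_a^k(x)-c_{k+1}(a_*)$ satisfy
$$\frac{\Delta_{k+1}}{D_{k+1}}=\frac{\Delta_k}{D_k}\Big(1+\frac{\Delta_k}{2c_{k+1}(a_*)}\Big)+O\Big(\frac{\varepsilon_n}{|D_{k+1}|}\Big).$$
Induction gives $|\Delta_k|\le C\varepsilon_n|D_k|$ for $k\le n$, and $\sum_{k<n}|\Delta_k/c_{k+1}(a_*)|=O(n^{-2})$. Hence
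$$(q_a^k)'(x)=(1+o(1))D_k\quad(k\le n),\qquad\partial_ac_{n+1}(a)=(\mathcal J+o(1))D_n.$$
Thus $c_{n+1}(a)$ moves almost linearly across an interval of length comparable to $n^{-5}$. For a proportion $1-o(1)$ of $a\in B(a_*,\varepsilon_n)$, it is at distance at least $n^{-8}$ from every $c_k(a_*)$ with $k\le n^2$. Fix such an $a\in E^L$.

**The test function.** A small neighbourhood of $0$ is mapped by $q_a^{n+1}$ to one side of $c_{n+1}(a)$. On that side, choose an interval $Y$ of length $h/n^3$, at distance between $h$ and $2h$ from $c_{n+1}(a)$, that contains no $c_k(a)$ with $k\le n^2$.

Let $\psi\ge0$ be a rescaled bump function on $Y$ with integral one. Fix $k$ with $(2k-1)\vartheta\ge1$, and put $\varphi=\psi^{(2k)}$. Then
$$\|\varphi\|_{C^r}\le C(n^3/h)^{2k+r+1}.$$
The sizes of $\varphi$ and $\psi$ are at most exponential in $n$, so old laps contribute $o(\delta)$ to the integrals below. At either parameter, the image of any other lap either misses $Y$ or contains it. In the second case the lap contributes $\int\psi\,p^{(2k)}$ to $\int\varphi\circ q^N$.

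At $a_*$, the upper bound in (8.1) and passage to the Cesàro limit give
$$|\mu_{a_*}(\varphi)|\le Cn^{16k+3}/h.$$

At $a$, all these contributions are nonnegative. Let $g_0$ be an inverse branch of $q_a^{n+1}$ on $Y$ with values near $0$. It has the form $g_0=\sqrt{(1-g_1)/a}$, where $g_1$ is the almost affine inverse of $q_a^n$ near $1$. Therefore
$$|g_0'|\ge c\delta^{1/2},\qquad Sg_0\ge\frac38\Big(\frac{g_1'}{1-g_1}\Big)^2\ge ch^{-2}.$$
Every inverse branch of the form $g=\tilde g\circ g_0$ has $Sg\ge Sg_0$. By (8.1), it satisfies $p^{(2k)}\ge ch^{-2k}p$ on $Y$. Keeping only these branches and taking the Cesàro limit gives
$$\mu_a(\varphi)\ge ch^{-2k}\Big(\int_{g_0(Y)}\psi\circ q_a^{n+1}\,d\mu_a-o(\delta)\Big)\ge ch^{-2k}\delta^{1/2}.$$
By the choice of $k$, this dominates the bound at $a_*$. For large $n$ we conclude that
$$\|\mu_a-\mu_{a_*}\|_{-r}\ge\delta^{1/2}h^{r+2}\ge\varepsilon_n^{\,1/2+(r+2)\vartheta}.$$

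Here $\vartheta$ is arbitrary, so Lemma 10 applies for every $r$ and every $\gamma'>1/2$. Its open sets are dense in every $C^r$. Their intersections with $C^\infty$ are therefore open and dense in $C^\infty$. Intersecting them over a sequence $\gamma'\downarrow1/2$ proves Theorem B. ∎

## References

[ACF] J. F. Alves, M. Carvalho, J. M. Freitas, *Statistical stability for Hénon maps of the Benedicks–Carleson type*, Ann. Inst. H. Poincaré C 27 (2010), 595–637. Section numbers refer to arXiv:math/0610602.

[ACF2] J. F. Alves, M. Carvalho, J. M. Freitas, *Statistical stability and continuity of SRB entropy for systems with Gibbs–Markov structures*, Comm. Math. Phys. 296 (2010), 739–767.

[AM] A. Avila, C. G. Moreira, *Statistical properties of unimodal maps: the quadratic family*, Ann. of Math. 161 (2005).

[Ba] V. Baladi, *Linear response despite critical points*, Nonlinearity 21 (2008).

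[BBS] V. Baladi, M. Benedicks, D. Schnellmann, *Whitney–Hölder continuity of the SRB measure for transversal families of smooth unimodal maps*, Invent. Math. 201 (2015).

[BS] V. Baladi, D. Smania, *Fractional susceptibility functions for the quadratic family: Misiurewicz–Thurston parameters*, Comm. Math. Phys. 385 (2021).

[BeS] E. Bedford, J. Smillie, *Polynomial diffeomorphisms of $\mathbb C^2$, VIII: quasi-expansion*, Amer. J. Math. 124 (2002).

[BC] M. Benedicks, L. Carleson, *The dynamics of the Hénon map*, Ann. of Math. 133 (1991), 73–169.

[BY93] M. Benedicks, L.-S. Young, *Sinai–Bowen–Ruelle measures for certain Hénon maps*, Invent. Math. 112 (1993), 541–576.

[BY00] M. Benedicks, L.-S. Young, *Markov extensions and decay of correlations for certain Hénon maps*, Astérisque 261 (2000), 13–56.

[dLS] A. de Lima, D. Smania, *Central limit theorem for the modulus of continuity of averages of observables on transversal families of piecewise expanding unimodal maps*, J. Inst. Math. Jussieu 17 (2018).

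[Ke] G. Keller, *Exponents, attractors and Hopf decompositions for interval maps*, Ergodic Theory Dynam. Systems 10 (1990).

[NS] T. Nowicki, D. Sands, *Non-uniform hyperbolicity and universal bounds for S-unimodal maps*, Invent. Math. 132 (1998).

[NvS] T. Nowicki, S. van Strien, *Invariant measures exist under a summability condition for unimodal maps*, Invent. Math. 105 (1991).

[Ru97] D. Ruelle, *Differentiation of SRB states*, Comm. Math. Phys. 187 (1997), 227–241.

[Ru09] D. Ruelle, *Structure and $f$-dependence of the a.c.i.m. for a unimodal map $f$ of Misiurewicz type*, Comm. Math. Phys. 287 (2009).

[Ru11] D. Ruelle, *Singularities of the susceptibility of an SRB measure in the presence of stable–unstable tangencies*, Phil. Trans. R. Soc. A 369 (2011), 482–493.

[Ts] M. Tsujii, *A simple proof for monotonicity of entropy in the quadratic family*, Ergodic Theory Dynam. Systems 20 (2000).

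[Yo] L.-S. Young, *Statistical properties of dynamical systems with some hyperbolicity*, Ann. of Math. 147 (1998), 585–650.
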